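\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\Lie{\mathcal L}
\def\Mb{\overline{M}}
\begin{document}

\title{Anti-de Sitter Black Holes, Weyl Curvature,\\ and Ambi-K\"ahler Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 1983, Hawking and Page \cite{HP} studied the Riemannian Schwarzschild--anti-de Sitter metrics, a family of complete Einstein metrics on $\RR^2\times S^2$. The small black holes in this family have negative specific heat, and the large ones have positive specific heat. They predicted that the linearized Einstein operator detects this difference. A small black hole should have one negative mode, like the one found by Gross, Perry, and Yaffe \cite{GPY} on the Schwarzschild instanton, and a large black hole should have none. Prestidge \cite{Pre} later confirmed this numerically, and Reall \cite{Rea} gave a general argument for expecting a negative mode when the specific heat is negative. Chru\'sciel, Delay, and Klinger \cite{CDK,Kli} then proved, by decomposing in spherical harmonics, that there are no zero modes except at the critical mass.

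Black holes can also rotate. The resulting {\sf Kerr--AdS metrics} \cite{Car,HHT} on $\RR^2\times S^2$, which are written out in \eqref{kerr} below, depend on a rotation parameter $a$ and a horizon radius $b>|a|$. When $a\neq 0$, their only continuous symmetries come from a $2$-torus, and much less is known about their deformations. The best evidence is again numerical. Monteiro, Perry, and Santos \cite{MPS} examined the torus-invariant perturbations of the complex metrics with imaginary $a$, and found a negative mode exactly when the specific heat at constant angular velocity is negative. Two basic questions about the Riemannian Kerr--AdS metrics therefore remain. Can other Einstein metrics with the same kind of boundary, perhaps with no symmetry, branch off from this family? And does thermodynamics correctly predict the index and nullity when all perturbations are allowed? This paper answers both questions, for all values of the parameters.

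To state the answers, let $\Mb$ be a compact connected $4$-manifold with interior $M$ and non-empty boundary $\Sigma$, and let $\rho$ be a defining function for $\Sigma$. A metric $h$ on $M$ is {\sf Poincar\'e--Einstein} if $\Ric=-3h$ and $\rho^2h$ extends to a smooth metric on $\Mb$. The conformal class induced on $\Sigma$ is its {\sf conformal infinity}. For the Kerr--AdS metrics, this is a locally conformally flat structure on $S^1\times S^2$.

Our approach is through the Weyl curvature. Wu \cite{Wu} discovered that a compact simply connected Einstein $4$-manifold with $\det(W^+)>0$ is conformally K\"ahler. LeBrun \cite{Leb} gave a second proof, in which the metric is rescaled by a power of the top eigenvalue of $W^+$, and Catino and Dameno \cite{CD} showed that this eigenvalue need only be simple. Biquard, Gauduchon, and LeBrun \cite{BGL} used this rescaling on domains with boundary, and applied it in both orientations to prove the rigidity of the Ricci-flat Kerr metrics. An infinitesimal version is due to Andersson and Araneda \cite{AA}. In these Ricci-flat problems, the boundary term decays at infinity. For a Poincar\'e--Einstein metric it instead tends to a finite integral over $\Sigma$, whose integrand has no sign. The main observation of this paper is that, when the conformal infinity is locally conformally flat, {\em the boundary terms for the two orientations cancel each other}. This gives a characterization of black holes by an open condition.

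\begin{main}
Let $(M,h)$ be an oriented Poincar\'e--Einstein $4$-manifold with locally conformally flat conformal infinity. Suppose that the largest eigenvalues of $\rho^{-3}W^+$ and $\rho^{-3}W^-$ are simple at every point of $\Mb$. Then, for each orientation, $h$ is conformal to a locally K\"ahler metric. If some component of $\Sigma$ has infinite fundamental group, the universal cover of $(M,h)$ is either a Kerr--AdS manifold or a Kottler manifold of positive mass with flat or hyperbolic horizon.
\end{main}

The proof is in \S\ref{pe}, where the Kottler metrics are also described. Theorem \ref{A} leads to the answer to our first question.

\begin{main}
Let $\mathscr M$ be the space of Poincar\'e--Einstein metrics on the interior of $\Mb=D^2\times S^2$ with locally conformally flat conformal infinity, topologized by $C^3$ convergence of $\rho^2h$ on $\Mb$. Then the metrics isometric to Kerr--AdS metrics form an open and closed subset of $\mathscr M$.
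\end{main}

This is proved in \S\ref{rigid}. The second question concerns the operator
$$L=\nabla^*\nabla-2\mathring{R},$$
acting on all square-integrable symmetric $2$-tensors. Its {\sf index} is the number of its negative eigenvalues, counted with multiplicity, and its {\sf nullity} is the dimension of its kernel.

\begin{main}
For the Kerr--AdS metric with parameters $b>|a|$, set
$$\mathcal J=3b^4-b^2+a^2(1+b^2).$$
If $\mathcal J>0$, then $L$ is strictly positive. If $\mathcal J=0$, it has index $0$ and nullity $1$. If $\mathcal J<0$, it has index $1$ and nullity $0$.
\end{main}

The proof is completed in \S\ref{modes}. Replacing $a$ by $ia$ in \cite[equation (16)]{MPS} shows that the specific heat at constant angular velocity is a positive multiple of $1/\mathcal J$, so Theorem \ref{C} is exactly the thermodynamic prediction.

All of these results concern real Riemannian metrics, and we prove nothing about the complex metrics of \cite{MPS}. Nor do we claim that every metric in $\mathscr M$ is Kerr--AdS.

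\section{Wu's Criterion, with Boundary Terms}\label{wu}

In this section, we derive a divergence identity for the top eigenspace of $W^+$. It is a variant of identities in \cite{Leb,BGL,CD,AA}. We give a direct proof, because we need a form in which both the boundary term and the error term are easy to read off.

Let $g$ be a Riemannian metric on an oriented $4$-manifold, and use it to identify vectors with $1$-forms. Choose a local frame $\omega_i=g(J_i\cdot,\cdot)$ for $\Lambda^+$, where $J_1$, $J_2$, and $J_3=J_1J_2$ are anti-commuting almost-complex structures. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. There are then $1$-forms $\eta_i$ such that
\begin{equation}\label{structure}
\nabla J_i=\eta_k\otimes J_j-\eta_j\otimes J_k,\qquad d\eta_i+\eta_j\wedge\eta_k=-\mathcal R(\omega_i),
\end{equation}
where $\mathcal R$ is the curvature operator. Its $\Lambda^+$ block is $W^++s/12$, and we write $W_{ij}$ for the matrix entries of $W^+$. Set $u_i=J_i\eta_i$. The following kind of frame calculation goes back to Derdzi\'nski \cite{Der}.

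\begin{lem}\label{divu}
The vector fields $u_i$ satisfy
$$\dv u_i=2W_{ii}+\frac{s}{6}+\langle u_j,u_k\rangle-\langle u_i,u_j+u_k\rangle .$$
\end{lem}

\begin{proof}
The first equation in \eqref{structure} gives
$$\dv u_1=\langle J_2\eta_1,\eta_3\rangle-\langle J_3\eta_1,\eta_2\rangle-\langle d\eta_1,\omega_1\rangle .$$
Since $\eta_i=-J_iu_i$, the first two terms add up to $-\langle u_1,u_2+u_3\rangle$. Since $|\omega_1|^2=2$, the second equation in \eqref{structure} shows that the last term contributes $2W_{11}+s/6+\langle J_1\eta_2,\eta_3\rangle$. Finally, $\langle J_1\eta_2,\eta_3\rangle=\langle u_2,u_3\rangle$.
\end{proof}

Now suppose that $W^+=f\psi$, where $f$ is a function and $\psi$ is a smooth trace-free self-adjoint endomorphism of $\Lambda^+$ whose largest eigenvalue is simple and identically equal to $1$. We use only frames with $\psi(\omega_1)=\omega_1$, so that
$$\psi=\left[\begin{array}{ccc}1&0&0\\0&-\frac12+\mu&\nu\\0&\nu&-\frac12-\mu\end{array}\right],\qquad \sigma^2:=\mu^2+\nu^2<\frac94 .$$
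Define
$$n=u_2-u_3,\qquad V=(\mu+\nu J_1)\,n .$$
Rotating $(J_2,J_3)$ through an angle $\xi$ multiplies $n$ by $e^{2\xi J_1}$, multiplies $\mu+\nu J_1$ by $e^{-2\xi J_1}$, and adds $d\xi$ to $\eta_1$. Reversing the signs of $J_1$ and $J_3$ changes neither $n$ nor $\mu+\nu J_1$. Thus $V$, $|n|^2$, and $\sigma^2$ are smooth and globally defined.

\begin{prop}\label{identity}
There is a universal constant $C$ such that
\begin{equation}\label{divV}
\left|\dv V-\Big(\frac34-\frac{\sigma^2}{3}\Big)|n|^2-4f\sigma^2\right|\leq C\,|n|\,|\delta\psi|
\end{equation}
and
\begin{equation}\label{nablaomega}
|\nabla\omega_1|\leq C\big(|n|+|\delta\psi|\big).
\end{equation}
\end{prop}

\begin{proof}
Fix a point, and rotate the frame so that $\nu$ and $\eta_1$ both vanish there. Set
$$p=\tfrac32-\mu,\qquad q=\tfrac32+\mu,\qquad y=\nabla\mu-J_1\nabla\nu .$$
At this point, \eqref{structure} gives
$$\nabla\psi=\left[\begin{array}{ccc}0&p\,\eta_3&-q\,\eta_2\\ p\,\eta_3&d\mu&d\nu\\-q\,\eta_2&d\nu&-d\mu\end{array}\right].$$
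Up to a constant factor, the $\omega_l$-component of $\delta\psi$ is $\sum_iJ_i(\nabla\psi)_{il}$. These three components are
$$-J_1(v_2+v_3),\quad J_2v_2,\quad J_3v_3,\qquad\text{where}\quad v_2=y+pu_3,\quad v_3=qu_2-y .$$
Hence $|v_2|+|v_3|\leq C|\delta\psi|$. Since $p+q=3$, we also have
$$3y=pq\,n+qv_2-pv_3,\qquad 3u_2=pn+v_2+v_3,\qquad 3u_3=-qn+v_2+v_3 .$$
The last two equations prove \eqref{nablaomega}. On the other hand, Lemma \ref{divu} gives
$$\dv n=2(W_{22}-W_{33})-2\langle u_1,n\rangle=4f\mu$$
at our point. Therefore
$$\dv V=\langle y,n\rangle+\mu\dv n=\frac{pq}{3}|n|^2+4f\mu^2+\frac13\langle qv_2-pv_3,n\rangle .$$
Since $\mu^2=\sigma^2$ and $pq=\frac94-\sigma^2$ there, this proves \eqref{divV}.
\end{proof}

Next, suppose that our manifold has a boundary $\Sigma$, with outward unit normal $e_0$ and induced metric $\hat\gamma$. The map $J\mapsto Je_0$ identifies $\Lambda^+|_\Sigma$ with $T\Sigma$. It takes our frame to an orthonormal frame $e_i=J_ie_0$ such that $(e_0,e_1,e_2,e_3)$ is positively oriented.

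\begin{lem}\label{flux}
If $\Sigma$ is totally umbilic, then $|\Lie_{e_1}\hat\gamma|\leq C|\nabla\omega_1|$. Moreover, at any point of $\Sigma$ where $\nu=0$,
\begin{equation}\label{fluxeq}
\langle V,e_0\rangle=\mu\,(\Lie_{e_1}\hat\gamma)(e_2,e_3).
\end{equation}
\end{lem}

\begin{proof}
There is a function $H$ with $\nabla_Xe_0=HX$ for all $X\in T\Sigma$, so
$$\nabla_Xe_1=\eta_3(X)e_2-\eta_2(X)e_3+HJ_1X .$$
The last term is skew-adjoint in $X$, and so does not contribute to $\Lie_{e_1}\hat\gamma$. This proves the first claim. It also shows that
$$(\Lie_{e_1}\hat\gamma)(e_2,e_3)=\eta_3(e_3)-\eta_2(e_2)=\langle n,e_0\rangle,$$
which proves the second.
\end{proof}

The right-hand side of \eqref{fluxeq} depends only on $\hat\gamma$, on $\psi|_\Sigma$, and on the orientation. It involves neither the mean curvature nor any normal derivative.

\section{Poincar\'e--Einstein Metrics}\label{pe}

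Let $h$ be Poincar\'e--Einstein, and let $\gamma$ represent its conformal infinity. There is then \cite{FG} a defining function $\rho$, and a product structure on a collar of $\Sigma$, for which
\begin{equation}\label{fg}
h=\frac{d\rho^2+\gamma_\rho}{\rho^2},\qquad \gamma_\rho=\gamma-\rho^2P+\rho^3\gamma_3+O(\rho^4),
\end{equation}
where $P$ is the Schouten tensor of $\gamma$ and $\tr\gamma_3=0$. This is called {\sf geodesic gauge}. In order to treat infinitesimal deformations later, we also allow metrics that are not Einstein.

\begin{defn}
A metric $h$ on $M$ is {\sf admissible} if it has the form \eqref{fg} near $\Sigma$, where $\gamma_\rho$ is smooth up to $\rho=0$ and $\gamma$ is locally conformally flat.
\end{defn}

From now on, $M$ is oriented. We always regard $W^\pm$ as endomorphisms of $\Lambda^\pm$, and we identify both $\Lambda^+|_\Sigma$ and $\Lambda^-|_\Sigma$ with $T\Sigma$ as in \S\ref{wu}.

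\begin{lem}\label{match}
If $h$ is admissible, then $\rho^{-3}W^+_h$ and $\rho^{-3}W^-_h$ extend smoothly to $\Mb$. Along $\Sigma$, they are equal to the same endomorphism $E$ of $T\Sigma$, namely the trace-free part of $-\frac32\gamma_3$.
\end{lem}

\begin{proof}
Since $\gamma$ is locally conformally flat, so is the metric
$$\bar g_0=d\rho^2+\gamma-\rho^2P+\tfrac14\rho^4P^2;$$
indeed, $\rho^{-2}\bar g_0$ is hyperbolic \cite[Chapter 7]{FG}. Now $\bar g=\rho^2h$ equals $\bar g_0+\rho^3\gamma_3+O(\rho^4)$. Modulo $O(\rho^2)$, the two curvature tensors therefore differ only in the components $R_{0i0j}$, and there the difference is $-3\rho(\gamma_3)_{ij}$. This contributes $-\frac32\rho\gamma_3$ to each of the two diagonal blocks of the curvature operator. Hence $W^\pm_{\bar g}=\rho E+O(\rho^2)$, and the claim follows because $W_h^\pm=\rho^2W^\pm_{\bar g}$.
\end{proof}

We say that an admissible metric has {\sf simple top eigenvalues} if the largest eigenvalues of $\rho^{-3}W_h^\pm$ are simple everywhere on $\Mb$. This does not depend on the choice of $\rho$. For such a metric, let $\alpha_\pm$ be the largest eigenvalues of $W_h^\pm$. Because $W^\pm$ is trace-free, the functions $\rho^{-3}\alpha_\pm$ are smooth and positive on $\Mb$. We now apply LeBrun's rescaling \cite{Leb} in each orientation, by setting
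$$g_\pm=\alpha_\pm^{2/3}h,\qquad \psi_\pm=\alpha_\pm^{-1}W_h^\pm,\qquad f_\pm=\alpha_\pm^{1/3}.$$
The $g_\pm$ are smooth metrics on $\Mb$, and $W^\pm_{g_\pm}=f_\pm\psi_\pm$, so \S\ref{wu} applies to each of them. Moreover, the divergence of a trace-free self-adjoint endomorphism $A$ of $\Lambda^\pm$ is conformally covariant: $\delta_{u^2h}(u^{-3}A)$ is a power of $u$ times $\delta_hA$. Consequently,
\begin{equation}\label{covariant}
\delta_{g_\pm}\psi_\pm\ \text{ is a power of $\alpha_\pm$ times }\ \delta_hW^\pm_h\quad\text{on }M.
\end{equation}

\begin{prop}\label{cancel}
If $h$ is admissible and has simple top eigenvalues, then
$$\sum_\pm\int_{M}\left[\Big(\frac34-\frac{\sigma_\pm^2}{3}\Big)|n_\pm|^2+4f_\pm\sigma_\pm^2\right]dv_{g_\pm}\leq C\sum_\pm\int_M|n_\pm|\,|\delta\psi_\pm|\,dv_{g_\pm},$$
where each term is computed with respect to the corresponding metric $g_\pm$.
\end{prop}

\begin{proof}
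By \eqref{divV} and the divergence theorem, it suffices to show that the fluxes of $V_+$ and $V_-$ through $\Sigma$ add up to zero. By Lemma \ref{match}, the metrics $g_+$ and $g_-$ agree at every point of $\Sigma$. They thus have the same unit normal $e_0$ and induce the same metric $\hat\gamma$. The same lemma shows that $\psi_+=\psi_-$ as endomorphisms of $T\Sigma$. Since $\Sigma$ is totally geodesic for $d\rho^2+\gamma_\rho$, it is umbilic for both $g_+$ and $g_-$.

Given a point of $\Sigma$, choose a frame $(e_1,e_2,e_3)$ as in Lemma \ref{flux} for $g_+$, with $\nu=0$ at that point. Then $(e_1,e_2,-e_3)$ is such a frame for $g_-$ and the reversed orientation, with the same value of $\mu$. Equation \eqref{fluxeq} now gives $\langle V_-,e_0\rangle=-\langle V_+,e_0\rangle$.
\end{proof}

For a nowhere-zero vector field $K$ on $(\Sigma,\gamma)$, let $\Pi_K$ be the orthogonal projection onto $K$, and set
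$$\mathcal E(K)=|K|_\gamma^{-3}\Big(\frac32\Pi_K-\frac12I\Big).$$
This transforms in the same way as $E$ when $\gamma$ is rescaled. Tensors of this form also occur in the characterization of Lorentzian Kerr--de Sitter metrics by their data at infinity \cite{MPSS}.

\begin{prop}\label{ambi}
Let $h$ be an admissible Einstein metric with simple top eigenvalues. Then $g_+$ and $g_-$ are locally K\"ahler, with opposite orientations. Moreover, $E=\mathcal E(K)$ for a nowhere-zero conformal Killing field $K$ on $\Sigma$, which is defined up to sign.
\end{prop}

\begin{proof}
The Bianchi identity and \eqref{covariant} give $\delta\psi_\pm=0$. Since $\sigma_\pm^2<9/4$, and since $f_\pm>0$ on $M$, Proposition \ref{cancel} forces $n_\pm$ and $\sigma_\pm$ to vanish on $\Mb$. By \eqref{nablaomega}, the top eigenforms are parallel. By Lemma \ref{flux}, the unit top eigenvector $K=e_1$ is a Killing field of $\hat\gamma$. Since $\hat\gamma=(\rho^{-3}\alpha_+)^{2/3}\gamma$, the top eigenvalue of $E$ is $|K|_\gamma^{-3}$. The other two eigenvalues are equal, because $\sigma_+=0$.
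\end{proof}

In the language of \cite{ACG}, the metric $h$ is thus locally {\sf ambi-K\"ahler}. To identify it, we first list the possibilities for $K$.

\begin{lem}\label{fields}
Let $\Sigma$ be a closed, connected, locally conformally flat $3$-manifold with infinite fundamental group, and let $\pm K$ be a nowhere-zero conformal Killing field on $\Sigma$. Then the universal cover $(\widetilde\Sigma,K)$ is conformally equivalent to one of the following, where $c>0$, $a\in\RR$, and $\partial_\varphi$ generates rotation of $S^2$ about an axis:
$$\big(\RR\times S^2,\ c(\partial_t+a\partial_\varphi)\big),\qquad(\RR\times\RR^2,\ c\,\partial_t),\qquad(\RR\times H^2,\ c\,\partial_t).$$
\end{lem}

\begin{proof}
By Liouville's theorem, $K$ is the pull-back, under the developing map, of a conformal Killing field $\widehat K$ on $S^3$. Let $Z$ be the zero set of $\widehat K$. The metric $|K|^{-2}\gamma$ on $\widetilde\Sigma$ is complete, and the developing map is a local isometry from it to the connected manifold $(S^3-Z,|\widehat K|^{-2}g_{S^3})$. This map is therefore a covering, and $Z\neq\varnothing$ because $\widetilde\Sigma$ is non-compact.

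Project stereographically from a point of $Z$. Then $\widehat K(x)=\lambda x+Ax+v$, where $A$ is skew. If $\lambda\neq0$, we can translate so that $v=0$, and we obtain the first case, with $t=\pm\log|x|$. If $\lambda=0$, we can translate so that $Av=0$. Then $A=0$ gives the second case. Likewise, $v=0$ gives the third, with $t$ the angle about the axis of $A$. Otherwise $\widehat K$ generates a screw motion, and $\widetilde\Sigma=\RR^3$. The deck transformations are then similarities preserving $\pm\widehat K$. They preserve its axis and its pitch, and hence the distance to the axis. This contradicts the compactness of $\Sigma$.
\end{proof}

Each of these three cases is realized by a classical metric. For $m>0$ and $\kappa\in\{0,\pm1\}$, let $(S_\kappa,g_\kappa)$ be the complete simply connected surface of curvature $\kappa$. The {\sf Kottler metric} of mass $m$ is
\begin{equation}\label{kottler}
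\frac{dr^2}{G}+G\,dt^2+r^2g_\kappa,\qquad G=r^2+\kappa-\frac{2m}{r}.
\end{equation}
If $b$ is the positive root of $G$ and $t$ has period $4\pi/G'(b)$, this is a complete Einstein metric on $\RR^2\times S_\kappa$. Both $W^+$ and $W^-$ have eigenvalues $(2,-1,-1)\,m/r^3$. The conformal infinity is $[dt^2+g_\kappa]$, and $E=\mathcal E((2m)^{-1/3}\partial_t)$.

The Riemannian {\sf Kerr--AdS metric} \cite{Car,HHT} is
\begin{equation}\label{kerr}
\begin{split}
h={}&U\Big(\frac{dr^2}{F}+\frac{d\theta^2}{D}\Big)+\frac{F}{(1+a^2)^2U}\big(D\,dt+a\sin^2\theta\,d\varphi\big)^2\\
&+\frac{D\sin^2\theta}{(1+a^2)^2U}\big(a(1+r^2)\,dt-(r^2-a^2)\,d\varphi\big)^2,
\end{split}
\end{equation}
where
$$U=r^2-a^2\cos^2\theta,\qquad D=1+a^2\cos^2\theta,\qquad F=(r^2-a^2)(r^2+1)-2mr .$$
Here $m>0$, $a\in\RR$, and $r\geq b$, where $b$ is the unique root of $F$ greater than $|a|$. Thus $2m=(b^2-a^2)(b^2+1)/b$, and $(b,a)\mapsto(m,a)$ is a diffeomorphism from $\{b>|a|\}$ onto $\RR^+\times\RR$. Smoothness at $r=b$ requires the identification $(t,\varphi)\sim(t+\beta,\varphi+\Theta)$, where $\Theta=\beta\Omega$ and
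\begin{equation}\label{periods}
\beta=\frac{4\pi b(b^2-a^2)}{N},\qquad\Omega=\frac{a(1+b^2)}{b^2-a^2},\qquad N=3b^4+(1-a^2)b^2+a^2 .
\end{equation}
Since $N-2|a|b(1+b^2)=(b-|a|)^2+b^2(b-|a|)(3b+|a|)$ is positive,
\begin{equation}\label{twist}
0<|\Theta|<2\pi\quad\text{whenever }a\neq0 .
\end{equation}
Now introduce the coordinates
\begin{equation}\label{coords}
z=\sqrt{r-b}\;e^{2\pi it/\beta},\qquad \cos\vartheta=\sqrt{\frac{1+a^2}{D}}\,\cos\theta,\qquad\chi=\varphi-\Omega t,
\end{equation}
and regard $(\vartheta,\chi)$ as spherical coordinates. Then \eqref{kerr} becomes a family of complete metrics on the fixed manifold $\CC\times S^2$, which is real-analytic jointly in the point and in $(b,a)$. With $|z|^{-2}$ as defining function near infinity, the compactified metrics also depend smoothly on $(b,a)$.

The eigenvalues of $W^\pm$ are
\begin{equation}\label{weylkerr}
(2,-1,-1)\,\frac{m}{(r\pm a\cos\theta)^3},
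\end{equation}
for a suitable orientation, and the top eigenforms are proportional to the self-dual and anti-self-dual parts of $dr\wedge(D\,dt+a\sin^2\theta\,d\varphi)$. In particular, $h$ has simple top eigenvalues. The boundary value of $r^{-2}h$ is
$$\frac{d\theta^2}{D}+\frac{D\,dt^2+\sin^2\theta\,d\varphi^2}{1+a^2}=\frac{D}{1+a^2}\big(dt^2+d\vartheta^2+\sin^2\vartheta\,d\varphi^2\big).$$
For this metric, $\partial_t+a\partial_\varphi$ has unit length and is dual to $(D\,dt+a\sin^2\theta\,d\varphi)/(1+a^2)$. In the coordinates $(t,\vartheta,\varphi)$, the conformal infinity is therefore the standard one on $\RR\times S^2$, and
\begin{equation}\label{data}
E=\mathcal E(K_{m,a}),\qquad K_{m,a}=(2m)^{-1/3}(\partial_t+a\partial_\varphi).
\end{equation}

To pass from the boundary to the interior, we use the following unique continuation theorem.

\begin{thm}[Biquard {\cite[Th\'eor\`emes 1--3]{Biq}}]\label{uc}
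If two Einstein metrics of the form \eqref{fg} have the same $\gamma$ and the same $\gamma_3$ near a point of $\Sigma$, then they agree near that point. If an infinitesimal Einstein deformation $\rho^{-2}\dot\gamma_\rho$ of such a metric is defined near $\Sigma$ and satisfies $\dot\gamma_\rho=o(\rho^3)$, then it vanishes near $\Sigma$.
\end{thm}

\setcounter{main}{0}
\begin{main}\label{A}
Let $(M,h)$ be an oriented Poincar\'e--Einstein $4$-manifold with locally conformally flat conformal infinity. Suppose that the largest eigenvalues of $\rho^{-3}W^+$ and $\rho^{-3}W^-$ are simple at every point of $\Mb$. Then, for each orientation, $h$ is conformal to a locally K\"ahler metric. If some component of $\Sigma$ has infinite fundamental group, the universal cover of $(M,h)$ is either a Kerr--AdS manifold or a Kottler manifold of positive mass with flat or hyperbolic horizon.
\end{main}

\begin{proof}
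The first assertion is part of Proposition \ref{ambi}. On a boundary component with infinite fundamental group, the field $K$ of that proposition is one of those in Lemma \ref{fields}. Choose $m$ so that $2m=c^{-3}$. Then $([\gamma],E)$ locally agrees with the boundary data of one of the models \eqref{kerr} or \eqref{kottler}. Since $\gamma_3=-\frac23E$, Theorem \ref{uc} shows that an open subset of $(M,h)$ is isometric to an open subset of this model. The model and the universal cover of $M$ are both complete and simply connected, and they are real-analytic because they are Einstein \cite[5.26]{Bes}. The local isometry therefore extends to a global one \cite[Chapter VI, \S6]{KN}.
\end{proof}

\section{Rigidity Results}\label{rigid}

The hypothesis of Theorem \ref{A} survives small perturbations, and this gives our first rigidity result.

\begin{main}\label{B}
Let $\mathscr M$ be the space of Poincar\'e--Einstein metrics on the interior of $\Mb=D^2\times S^2$ with locally conformally flat conformal infinity, topologized by $C^3$ convergence of $\rho^2h$ on $\Mb$. Then the metrics isometric to Kerr--AdS metrics form an open and closed subset of $\mathscr M$.
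\end{main}

\begin{proof}
The Weyl curvature of $\bar g=\rho^2h$ vanishes on $\Sigma$, and it varies continuously in $C^1(\Mb)$ as $h$ varies in $\mathscr M$. Hence $\rho^{-3}W_h=\rho^{-1}W_{\bar g}$ varies continuously in $C^0(\Mb)$. By \eqref{weylkerr}, every $h\in\mathscr M$ close to a Kerr--AdS metric thus has simple top eigenvalues. Now $\pi_1(\Sigma)$ is infinite, while $M$ is simply connected and is not diffeomorphic to $\RR^4$. Theorem \ref{A} therefore shows that $h$ is Kerr--AdS.

Next, suppose that $h_j\to h$ in $\mathscr M$, where $h_j$ is Kerr--AdS with parameters $(b_j,a_j)$. Then $|W_{h_j}|\leq C\rho^3$, uniformly in $j$. At each of the two poles $\{r=b,\ \sin\theta=0\}$ of \eqref{kerr}, the largest eigenvalue of $W$ is
$$\frac{2m}{(b-|a|)^3}\geq\frac{1+b^2}{(b-|a|)^2}\geq1 .$$
It follows that $b_j-|a_j|\geq c\sqrt{1+b_j^2}$ for some $c>0$. It also follows that the poles of $h_j$ stay in a fixed compact subset of $M$, and so remain a bounded distance apart. But \eqref{kerr} is at least $(U/D)\,d\theta^2$, so their distance is at least
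$$c\,b_j\int_0^\pi(1+b_j^2\cos^2\theta)^{-1/2}d\theta,$$
which would tend to infinity with $b_j$. A subsequence of $(b_j,a_j)$ therefore converges within $\{b>|a|\}$. Taking pointed limits based at a pole, we conclude that $h$ is the Kerr--AdS metric with the limiting parameters.
\end{proof}

Theorem \ref{B} does not rule out infinitesimal deformations that fail to be integrable. To deal with these, we linearize the argument of \S\ref{pe}. For the rest of the paper, $(M,h)$ is a Kerr--AdS manifold, and $\ker L$ denotes the $L^2$ kernel.

\begin{lem}\label{gauge}
Every $k\in\ker L$ is trace-free and divergence-free, and so is an infinitesimal Einstein deformation. Moreover, there is a vector field $X$, with $|X|_h\to0$ at infinity, such that near $\Sigma$
$$k':=k+\Lie_Xh=\rho^{-2}\dot\gamma_\rho,\qquad\dot\gamma_\rho=\rho^3\dot\gamma_3+O(\rho^4),\qquad\tr\dot\gamma_3=0,$$
where $\dot\gamma_\rho$ is a family of tensors on $\Sigma$ that is smooth up to $\rho=0$.
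\end{lem}

\begin{proof}
This is standard (cf.\ \cite{Biq}), but we recall the argument. The trace and divergence of $k$ are in $L^2$, and they satisfy $(\nabla^*\nabla+6)\tr k=0$ and $(\nabla^*\nabla+3)\delta k=0$. They therefore vanish.

The operator $L$ is elliptic and uniformly degenerate. Its indicial roots are the constants $0$, $3$, $-1$, $4$, and $(3\pm\sqrt{33})/2$, and its model on hyperbolic space is invertible on $L^2$ \cite{Lee}. By Mazzeo's regularity theorem \cite[\S7]{Maz}, an $L^2$ solution is thus polyhomogeneous: it has an expansion in terms $\rho^w(\log\rho)^l$ with smooth coefficients, whose leading exponent is an indicial root. In particular, $|k|_h=O(\rho^{5/2})$.

Write $X=u\rho\partial_\rho+Y$, with $Y$ tangent to $\Sigma$. The condition $k'(\partial_\rho,\cdot)=0$ then reads
$$2\rho\,\partial_\rho u=-\rho^2k(\partial_\rho,\partial_\rho),\qquad\gamma_\rho(\partial_\rho Y,\cdot)=-\rho\,d_\Sigma u-\rho^2k(\partial_\rho,\cdot)|_{T\Sigma}.$$
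Integrate these equations from $\rho=0$, and cut off the solution away from $\Sigma$. This gives $|X|_h=O(\rho^{5/2})$, and a polyhomogeneous $\dot\gamma_\rho=O(\rho^{5/2})$. In geodesic gauge, the linearized Einstein equations express
$$\rho\partial_\rho(\rho\partial_\rho-3)\big(\dot\gamma_\rho-\tfrac13(\tr_\gamma\dot\gamma_\rho)\gamma\big)\qquad\text{and}\qquad\rho\partial_\rho(\rho\partial_\rho-2)\tr_\gamma\dot\gamma_\rho$$
as $\rho$ times operators, with smooth coefficients, in $\rho\partial_\rho$ and tangential derivatives, applied to $\dot\gamma_\rho$. The leading term of the expansion must therefore be a trace-free multiple of $\rho^3$, with no logarithm. By induction, all later terms are integer powers of $\rho$, again with no logarithms.
\end{proof}

\begin{lem}\label{linear}
For each $k\in\ker L$, there is a unique conformal Killing field $\dot K$ on $\Sigma$ such that
$$-\frac32\dot\gamma_3=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\mathcal E(K_{m,a}+\epsilon\dot K).$$
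This field depends linearly on $k$.
\end{lem}

\begin{proof}
For small $\epsilon$, the metric $h_\epsilon=h+\epsilon k'$ is admissible and has simple top eigenvalues. The associated objects $g_\pm$, $\psi_\pm$, and $f_\pm$ are smooth on $\Mb$, jointly with $\epsilon$. Since $h_\epsilon$ is Einstein to first order, the Bianchi identity and \eqref{covariant} show that $\delta\psi_\pm$ and its $\epsilon$-derivative vanish on $M$ when $\epsilon=0$. By continuity they vanish on $\Mb$, so $\delta\psi_\pm=O(\epsilon^2)$ uniformly. Proposition \ref{cancel}, the Cauchy--Schwarz inequality, and \eqref{nablaomega} now give
$$\int_M\big(|\nabla\omega_1|^2+f_+\sigma_+^2\big)\,dv_{g_+}=O(\epsilon^4).$$
Here $|\nabla\omega_1|$ and $\sigma_+$ are norms of tensors that are smooth in $\epsilon$ and in the point of $\Mb$. These tensors must therefore vanish to first order at $\epsilon=0$, first on $M$ and then, by continuity, on $\Mb$.

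Let $K_\epsilon$ be the $\hat\gamma_\epsilon$-unit top eigenvector of $E_\epsilon$, with $K_0=K_{m,a}$. We have shown that $E_\epsilon=\mathcal E(K_\epsilon)+O(\epsilon^2)$, and Lemma \ref{flux} gives $\Lie_{K_\epsilon}\hat\gamma_\epsilon=O(\epsilon^2)$. All the metrics $\hat\gamma_\epsilon$ belong to the fixed class $[\gamma]$. Hence $\dot K=dK_\epsilon/d\epsilon|_{\epsilon=0}$ is a conformal Killing field with the required property. Uniqueness and linearity hold because the differential of $\mathcal E$ is pointwise injective.
\end{proof}

Not every $\dot K$ can occur, because $k$ must also be smooth at the horizon. To exploit this, we use a variant of Nomizu's extension theorem for Killing fields \cite{Nom}.

\begin{lem}\label{nomizu}
Let $k$ be a real-analytic symmetric $2$-tensor on $M$. Then any solution $Z$ of $\Lie_Zh=k$ on a connected open subset extends to a solution on $M$. On any connected domain, a solution is determined by its germ at one point.
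\end{lem}

\begin{proof}
The usual prolongation of the Killing equation expresses $\nabla Z$ and $\nabla(dZ^\flat)$ linearly in terms of $Z$, $dZ^\flat$, $k$, and $\nabla k$. Solutions thus correspond to parallel sections $(1,Z,dZ^\flat)$ of a real-analytic connection on $\RR\oplus TM\oplus\Lambda^2$. For an analytic connection, the local holonomy group equals the restricted holonomy group \cite[Chapter II, \S10]{KN}. Since $M$ is simply connected, every local parallel section therefore extends.
\end{proof}

\begin{prop}\label{kernel}
If $\mathcal J\neq0$, then $\ker L=0$. If $\mathcal J=0$, then $\dim\ker L\leq1$.
\end{prop}

\begin{proof}
Every $k\in\ker L$ is real-analytic, by elliptic regularity. We first show that $k\mapsto\dot K$ is injective. If $\dot K=0$, then $\dot\gamma_3=0$, so Theorem \ref{uc} gives $k=-\Lie_Xh$ on a collar of $\Sigma$. By Lemma \ref{nomizu}, $k=\Lie_Zh$ on all of $M$, where $Z=-X$ near $\Sigma$. Since $k$ is trace-free and divergence-free, $(\nabla^*\nabla+3)Z=0$. But $|Z|\to0$ at infinity, so the maximum principle gives $Z=0$, and hence $k=0$.

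Next, $\Sigma$ is conformal to the quotient of $\RR^3-\{0\}$ by $x\mapsto e^\beta R_\Theta x$, where $R_\Theta$ is a rotation through the angle $\Theta$. Its conformal Killing fields are therefore spanned by $\partial_t$ and the infinitesimal rotations that commute with $R_\Theta$. If $a\neq0$, then \eqref{twist} shows that $\dot K$ is a combination of $\partial_t$ and $\partial_\varphi$. If $a=0$, we can arrange this by applying an isometry in $\mathbf{SO}(3)$ to $k$. In either case, $\dot K$ is the derivative of $K_{m,a}$ along a unique variation $(\dot b,\dot a)$ of the parameters. We claim that the induced variations of the periods satisfy
\begin{equation}\label{fixed}
\dot\beta=\dot\Theta=0 .
\end{equation}

To see this, we differentiate \eqref{kerr} along $(\dot b,\dot a)$ in two ways. First, let $\ell$ be the derivative with $(r,t,\vartheta,\varphi)$ held fixed. The metrics \eqref{kerr} are invariant under $\partial_t$ and $\partial_\varphi$, so for large $r$ they all descend to a collar $\mathcal U$ of $\Sigma$ in our fixed manifold $M$. There they have the same conformal infinity, and their boundary data are given by \eqref{data}. Put this smooth family in geodesic gauge with respect to $\gamma$. Its derivative then has the same leading coefficient $\dot\gamma_3$ as $k'$. After shrinking $\mathcal U$, Theorem \ref{uc} therefore gives
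$$k-\ell=\Lie_{Y_1}h$$
for some vector field $Y_1$ on $\mathcal U$.

Second, let $\dot h$ be the derivative with the coordinates \eqref{coords} held fixed. This is a real-analytic tensor on all of $M$. On the universal cover of $\mathcal U$, the chain rule gives
$$\dot h-\ell=\Lie_{Y_2}h,\qquad Y_2=\dot b\,\partial_r+\frac t\beta\big(\dot\beta\,\partial_t+\dot\Theta\,\partial_\varphi\big).$$
Thus $Y_1-Y_2$ solves $\Lie_Zh=k-\dot h$ on this cover. By Lemma \ref{nomizu}, it is the pull-back of a vector field on $M$. Hence $Y_2$ is invariant under $(t,\varphi)\mapsto(t+\beta,\varphi+\Theta)$, and this proves \eqref{fixed}.

It follows that $(\dot b,\dot a)$ lies in the kernel of the differential of $(T,\Omega)$, where $T=4\pi/\beta$. From \eqref{periods}, we compute
\begin{align*}
T_b&=2+\frac{(b^2-1)(b^2+a^2)}{b^2(b^2-a^2)}-\frac{4a^2(1+b^2)}{(b^2-a^2)^2},&T_a&=\frac{4ab(1+b^2)}{(b^2-a^2)^2},\\
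\Omega_b&=-\frac{2ab(1+a^2)}{(b^2-a^2)^2},&\Omega_a&=\frac{(1+b^2)(b^2+a^2)}{(b^2-a^2)^2},
\end{align*}
and hence
$$T_b\Omega_a-T_a\Omega_b=\frac{1+b^2}{b^2(b^2-a^2)^2}\,\mathcal J .$$
Since $\Omega_a>0$, this differential has trivial kernel if $\mathcal J\neq0$, and a $1$-dimensional kernel if $\mathcal J=0$. This proves the proposition when $a\neq0$. When $a=0$, the equation $\dot\Omega=0$ forces $\dot a=0$. Then $\dot K$ is a multiple of $\partial_t$, so it was unaffected by our preliminary rotation, and the same conclusion follows.
\end{proof}

\section{Negative Modes}\label{modes}

Proposition \ref{kernel} shows that an eigenvalue of $L$ can only cross zero along the curve $\mathcal J=0$. To compute the index, it will thus be enough to examine one metric on each side of this curve. Let
$$Q(k)=\int_M\big(|\nabla k|^2-2\langle\mathring Rk,k\rangle\big)\,dv_h$$
be the quadratic form of $L$, defined on $H^1$.

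The operator $L$ preserves the splitting into pure-trace and trace-free tensors, and acts on the former as $\nabla^*\nabla+6$. The trace-free tensors form the bundle $\Lambda^+\otimes\Lambda^-$, on which $\mathring R=I+W^+\otimes I+I\otimes W^-$. Thus $\mathring R\leq1+\alpha_++\alpha_-$. Koiso's Weitzenb\"ock formula \cite[\S12.H]{Bes} gives $\int|\nabla k|^2\geq\int(\langle\mathring Rk,k\rangle+3|k|^2)$, and so
\begin{equation}\label{koiso}
Q(k)\geq\int_M(2-\alpha_+-\alpha_-)|k|^2\,dv_h
\end{equation}
for every $k\in H^1$. Since $\alpha_\pm\to0$ at infinity, the essential spectrum of $L$ is contained in $[2,\infty)$.

\begin{lem}\label{ends}
Suppose that $a=0$. If $b>\sqrt2$, then $L$ is strictly positive. If $b<1/3$, then $L$ has a negative eigenvalue.
\end{lem}

\begin{proof}
The metric is now \eqref{kottler} with $\kappa=1$ and $2m=b^3+b$, and $\alpha_\pm$ both equal $\alpha=2m/r^3$. The positive function $r^{-3}$ satisfies
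$$\nabla^*\nabla r^{-3}=3r^{-2}(G/r^2)'=(9\alpha-6r^{-2})\,r^{-3}.$$
Consequently, $\int|\nabla u|^2\geq\int(9\alpha-6r^{-2})u^2$ for every $u\in H^1$. Taking $u=|k|$, and using Kato's inequality and $\mathring R\leq1+2\alpha$, we obtain
$$Q(k)\geq\int_M(5\alpha-2-6r^{-2})|k|^2\,dv_h .$$
Adding twice this inequality to five times \eqref{koiso} yields
$$7\,Q(k)\geq6\int_M(1-2r^{-2})|k|^2\,dv_h,$$
which proves the first claim.

For the second, consider the smooth trace-free $H^1$ tensor
$$k=r^{-2}\Big(\frac{dr^2}{G}+G\,dt^2-r^2g_{S^2}\Big).$$
It satisfies $|k|^2=4r^{-4}$, $|\nabla k|^2=32Gr^{-6}$, and $\mathring Rk=(1+2\alpha)k$. Therefore
$$Q(k)=16\pi\beta\int_b^\infty\big(6+8r^{-2}-12\alpha\big)\frac{dr}{r^2}=16\pi\beta\Big(\frac3b-\frac1{3b^3}\Big),$$
and this is negative when $b<1/3$.
\end{proof}

\begin{main}\label{C}
For the Kerr--AdS metric with parameters $b>|a|$, set
$$\mathcal J=3b^4-b^2+a^2(1+b^2).$$
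If $\mathcal J>0$, then $L$ is strictly positive. If $\mathcal J=0$, it has index $0$ and nullity $1$. If $\mathcal J<0$, it has index $1$ and nullity $0$.
\end{main}

\begin{proof}
Let $\lambda_1\leq\lambda_2$ be the first two min-max values of $Q(k)/\|k\|^2_{L^2}$. In the coordinates \eqref{coords}, the compactified metrics depend smoothly on $(b,a)$. The metrics themselves therefore vary continuously in the uniform $C^2$ norm of any one of them, and so $\lambda_1$ and $\lambda_2$ are continuous functions of $(b,a)$. Any min-max value less than $2$ is an eigenvalue. By Proposition \ref{kernel}, neither function can vanish where $\mathcal J\neq0$.

In terms of $c=a/b\in(-1,1)$, we have
$$\mathcal J=b^2\big[(3+c^2)b^2-(1-c^2)\big].$$
The regions $\{\mathcal J>0\}$ and $\{\mathcal J<0\}$ are thus both connected, and $\{\mathcal J=0\}$ is their common boundary. Lemma \ref{ends} now shows that $\lambda_1>0$ throughout the first region, and that $\lambda_1<0$ throughout the second. Hence $\lambda_1=0$ along $\mathcal J=0$. Since the kernel there has dimension at most $1$, we also have $\lambda_2>0$ along this curve. By continuity, $\lambda_2$ is positive at some points of $\{\mathcal J<0\}$, and it is therefore positive on that whole region.
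\end{proof}

When $\ker L=0$, the deformation theorem of Biquard \cite{Biq0} and Lee \cite[Theorem A]{Lee} provides a conformally compact Einstein filling of every nearby conformal class on the boundary. Theorem \ref{C} therefore also has the following consequence.

\begin{cor}
Let $h$ be a Kerr--AdS metric with $\mathcal J\neq0$. Then every smooth conformal structure on $S^1\times S^2$ that is sufficiently $C^{3}$-close to the conformal infinity of $h$ is the conformal infinity of a conformally compact Einstein metric on $\RR^2\times S^2$.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AA} L.~Andersson and B.~Araneda, {\em Infinitesimal rigidity of Hermitian gravitational instantons}, arXiv:2601.17206.

\bibitem{ACG} V.~Apostolov, D.~M.~J. Calderbank, and P.~Gauduchon, {\em Ambitoric geometry I: Einstein metrics and extremal ambik\"ahler structures}, J. Reine Angew. Math. 721 (2016).

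\bibitem{Bes} A.~L. Besse, {\em Einstein Manifolds}, Springer, 1987.

\bibitem{Biq0} O.~Biquard, {\em M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque 265 (2000).

\bibitem{Biq} O.~Biquard, {\em Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008); arXiv:0708.4346.

\bibitem{BGL} O.~Biquard, P.~Gauduchon, and C.~LeBrun, {\em Gravitational instantons, Weyl curvature, and conformally K\"ahler geometry}, Int. Math. Res. Not. (2024).

\bibitem{Car} B.~Carter, {\em Hamilton--Jacobi and Schr\"odinger separable solutions of Einstein's equations}, Comm. Math. Phys. 10 (1968).

\bibitem{CD} G.~Catino and D.~Dameno, {\em Conformal K\"ahler rigidity of Einstein four-manifolds}, arXiv:2607.21538.

\bibitem{CDK} P.~T. Chru\'sciel, E.~Delay, and P.~Klinger, {\em On non-degeneracy of Riemannian Schwarzschild--anti de Sitter metrics}, arXiv:1710.07597.

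\bibitem{Der} A.~Derdzi\'nski, {\em Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).

\bibitem{FG} C.~Fefferman and C.~R. Graham, {\em The Ambient Metric}, Ann. of Math. Studies 178, Princeton, 2012.

\bibitem{GPY} D.~J. Gross, M.~J. Perry, and L.~G. Yaffe, {\em Instability of flat space at finite temperature}, Phys. Rev. D 25 (1982).

\bibitem{HHT} S.~W. Hawking, C.~J. Hunter, and M.~M. Taylor-Robinson, {\em Rotation and the AdS/CFT correspondence}, Phys. Rev. D 59 (1999), 064005.

\bibitem{HP} S.~W. Hawking and D.~N. Page, {\em Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983).

\bibitem{Kli} P.~Klinger, {\em Non-degeneracy of Riemannian Schwarzschild--anti de Sitter metrics: Birkhoff-type results in linearized gravity}, arXiv:1806.05023.

\bibitem{KN} S.~Kobayashi and K.~Nomizu, {\em Foundations of Differential Geometry}, Vol.~I, Interscience, 1963.

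\bibitem{Leb} C.~LeBrun, {\em Einstein manifolds, self-dual Weyl curvature, and conformally K\"ahler geometry}, Math. Res. Lett. 28 (2021).

\bibitem{Lee} J.~M. Lee, {\em Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006).

\bibitem{MPSS} M.~Mars, T.-T. Paetz, J.~M.~M. Senovilla, and W.~Simon, {\em Characterization of (asymptotically) Kerr--de Sitter-like spacetimes at null infinity}, Classical Quantum Gravity 33 (2016).

\bibitem{Maz} R.~Mazzeo, {\em Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations 16 (1991).

\bibitem{MPS} R.~Monteiro, M.~J. Perry, and J.~E. Santos, {\em Semiclassical instabilities of Kerr--AdS black holes}, arXiv:0905.2334.

\bibitem{Nom} K.~Nomizu, {\em On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960).

\bibitem{Pre} T.~Prestidge, {\em Dynamic and thermodynamic stability and negative modes in Schwarzschild--anti-de Sitter}, Phys. Rev. D 61 (2000), 084002.

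\bibitem{Rea} H.~S. Reall, {\em Classical and thermodynamic stability of black branes}, Phys. Rev. D 64 (2001), 044005.

\bibitem{Wu} P.~Wu, {\em Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant}, Int. Math. Res. Not. (2021).

\end{thebibliography}

\end{document}
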